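\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Zq}{\mathbf{Z}_q}
\newcommand{\bE}{\mathbb{E}}

\begin{document}

\title[Rohlin flows and McDuff decompositions]{Rohlin Flows and Non-Uniqueness of McDuff Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct continuum many non-McDuff $\mathrm{II}_1$ factors, no two of which are stably isomorphic, whose tensor products with the hyperfinite $\mathrm{II}_1$ factor $R$ are all isomorphic. Thus McDuff decompositions are not unique. We also find, on a single non-McDuff factor, continuum many Rohlin flows which are pairwise not cocycle conjugate, even after amplification, and which become conjugate after tensoring with the trivial flow on $R$. The factors are amalgamated free products over a Cartan subalgebra. They differ by $2$-cocycles which $R$ absorbs, and we prove that these cocycles are non-trivial by a noise sensitivity estimate.
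\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that the hyperfinite $\mathrm{II}_1$ factor $R$ cannot be cancelled from its tensor products with non-McDuff factors, nor from its tensor products with Rohlin flows on them.

The classification of group actions on $R$, due to Connes \cite{C1} for single automorphisms and to Ocneanu \cite{O} for discrete amenable groups, rests on central sequences and on splitting off copies of $R$. For flows, the relevant condition on central sequences is the Rohlin property of Kishimoto \cite{Ksm} and Kawamuro \cite{Kwm}. Masuda--Tomatsu \cite{MT} classified Rohlin flows on arbitrary separable von Neumann algebras up to strong cocycle conjugacy. Recently, Houdayer--Marrakchi \cite{HM} classified all flows on $R$ with full Connes spectrum, and the actions which absorb the trivial action on $R$ have been characterized by Szab\'o--Wouters \cite{SW}. Much less is known for factors which do not absorb $R$. Shimada \cite{S} found the first Rohlin flows on such factors, using amalgamated free products over Cartan subalgebras, and showed that cocycle conjugacy is strictly coarser than strong cocycle conjugacy for them. One would like to reduce the non-McDuff case to the McDuff case by tensoring with $R$. This leads to the question of whether anything is lost by doing so.

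The question is already a basic one when there is no flow. A \emph{McDuff decomposition} of a $\mathrm{II}_1$ factor is a decomposition $M\otimes R$ in which $M$ is a non-McDuff $\mathrm{II}_1$ factor. It is called unique if $M$ is determined up to stable isomorphism. Popa \cite{P2} proved uniqueness when $M$ does not have property Gamma. In the presence of property Gamma, Hoff \cite{H} showed that uniqueness up to unitary conjugacy fails. Nevertheless, Ioana--Spaas \cite{IS} proved uniqueness up to stable isomorphism for the crossed products by all free ergodic probability measure preserving (hereafter pmp) actions of non-abelian free groups. They also proved it for those actions of non-inner amenable groups which have the property of Jones--Schmidt \cite{JS}. To our knowledge, no factor with two essentially different McDuff decompositions was known.

\bigskip

Our main result is the following.

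\begin{theo}\label{main}
\textup{(1)} There are continuum many separable non-McDuff $\mathrm{II}_1$ factors $M_a$, pairwise not stably isomorphic, such that the factors $M_a\otimes R$ are all isomorphic.

\textup{(2)} There are a separable non-McDuff $\mathrm{II}_1$ factor $M$ and continuum many Rohlin flows $\theta^a$ on $M$ such that the flows $\theta^a\otimes\id_R$ are all conjugate, while no two of the flows $\theta^a\otimes\id_{B(\ell^2)}$ are cocycle conjugate.
\end{theo}

A field of automorphisms of $R$ which is constant modulo inner automorphisms along an equivalence relation defines a scalar $2$-cocycle, and twisting by this cocycle has no effect after tensoring with $R$. The difficulty is to find a field for which the cocycle is not a coboundary. This is done in Theorem \ref{cocycle}. Our automorphisms are circuits with two layers on a chain of matrix algebras of rapidly growing size, whose gates are polar parts of random matrices. A trivialization of the cocycle would select a line in a projective representation in a way which is both equivariant and stable under a small noise. Lemma \ref{noline} shows that no such selection exists. In Section \ref{sec4} we build the factors and the flows, and in Section \ref{sec5} we distinguish them.

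Several ingredients come from elsewhere. The use of fields of automorphisms in this problem, and the role of the Jones--Schmidt property, are suggested by \cite{IS}. Pairing a chain in two ways so that a projective representation is left at its end is familiar from quantum spin chains \cite{CGW}. The counting in Lemma \ref{onelevel} is in the spirit of the norm bounds for graph matrices \cite{AMP}. The use of amalgamated free products follows Ueda \cite{U} and Shimada \cite{S}.

\section{Preliminaries}

We recall the results which will be used. Von Neumann algebras have separable preduals, $\otimes$ is their spatial tensor product, and equivalence relations have countable classes.

\subsection{The Rohlin property}

Let $M$ be a $\mathrm{II}_1$ factor and let $\mathcal U$ be a free ultrafilter on $\mathbf N$. By \cite{Mc}, $M$ is McDuff, that is, $M\cong M\otimes R$, if and only if $M'\cap M^{\mathcal U}$ is not abelian.

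\begin{defi}\textup{(Kawamuro \cite{Kwm}, Masuda--Tomatsu \cite{MT})}
A flow $\theta$ on $M$ has the Rohlin property if for each $p\in\mathbf R$ there is a central sequence of unitaries $(u_n)$ such that $\|\theta_t(u_n)-e^{-ipt}u_n\|_2\to0$ uniformly for $t$ in compact sets.
\end{defi}

\subsection{Amalgamated free products}

Let $\cS$ be a pmp equivalence relation on $W$ and let $c$ be a $\mathbf T$-valued $2$-cocycle on $\cS$. The algebra $L(\cS,c)$ of Feldman--Moore \cite{FM} is generated by the bounded kernels which are supported on finitely many graphs of partial isomorphisms, with the product
\[ (ab)(w,w'')=\sum_{w'}a(w,w')b(w',w'')c(w,w',w''). \]
It contains $D=L^\infty(W)$ as a Cartan subalgebra. An isomorphism of Cartan inclusions induces an isomorphism of the relations which preserves the cohomology classes of the cocycles.

We write $\cS=*_i\cS_i$ if the subrelations $\cS_i$ generate $\cS$ and there is no closed chain $w_0,w_1,\dots,w_m=w_0$ with $m\geq1$, $w_{l-1}\neq w_l$, $(w_{l-1},w_l)\in\cS_{i_l}$ and $i_l\neq i_{l+1}$. In this case $L(\cS,c)$ is the free product of the algebras $L(\cS_i,c)$ amalgamated over $D$.

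\begin{theo}\label{cartan}\textup{(Theorem 1.3 of Ioana \cite{I}, with Theorem A.1 of Popa \cite{P1})}
Let $M=M_1*_DM_2$ be a tracial amalgamated free product which is a factor, and suppose that $D$ is a Cartan subalgebra of $M$. If $M_1$ and $M_2$ have no amenable direct summands, then every Cartan subalgebra of $M$ is unitarily conjugate to $D$.
\end{theo}

\begin{theo}\label{kurosh}\textup{(Sections 5 and 6 of Alvarez--Gaboriau \cite{AG})}
Let $\cS=*_i\cS_i$ be a countable free product of pmp relations. Let $\mathcal T\subset\cS$ be a subrelation on a non-null set which is nowhere hyperfinite and whose first $\ell^2$-Betti number vanishes. Then, up to a null set, the domain of $\mathcal T$ has a countable partition such that the restriction of $\mathcal T$ to each part is carried into some $\cS_j$ by a partial isomorphism with graph in $\cS$.
\end{theo}

We also need a special case of Popa's cocycle superrigidity theorem.

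\begin{theo}\label{popa}\textup{(Popa \cite{P3})}
A measurable $1$-cocycle for a Bernoulli action of $\mathrm{SL}_3(\mathbf Z)$ with values in a closed subgroup of the unitary group of a $\mathrm{II}_1$ factor is cohomologous to a homomorphism.
\end{theo}

\subsection{Noise operators}

Let $q$ be a prime, $\Zq=\mathbf Z/q\mathbf Z$ and $\zeta=e^{2\pi i/q}$. For a finite set $E$, identify $\chi\in\Zq^E$ with the character $x\mapsto\zeta^{\langle\chi,x\rangle}$ of $\Zq^E$, and let $|\chi|$ be the size of its support. Put $N\chi=|\chi|\chi$. For $z\geq0$, the operator $e^{-zN}$ resamples each coordinate independently with probability $1-e^{-z}$. The following two estimates do not depend on $E$.

(H) There is $r_q>0$ such that $\|r^Nf\|_{L^3}\leq\|f\|_{L^2}$ for $0<r\leq r_q$. This is hypercontractivity (Chapter 10 of \cite{OD}).

(A) For $|\arg z|<\pi/3$, the operator $e^{-zN}$ is a contraction on $L^3$. This holds for every symmetric Markov semigroup (Chapter III of Stein \cite{St}). By the Marcinkiewicz--Zygmund theorem, it also holds for functions with values in a Hilbert space.

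\section{Construction of $2$-cocycles}\label{sec3}

The purpose of this section is to prove the following theorem.

\begin{theo}\label{cocycle}
For each prime $q$, there are an ergodic pmp relation $\cR$ on a diffuse standard probability space $Y$ and Borel maps $\varphi:Y\to\Aut(R)$ and $v:\cR\to U(R)$ with the following properties.

\textup{(1)} We have $v(y,y)=1$ and $\varphi_y=\Ad v(y,y')\circ\varphi_{y'}$ for $(y,y')\in\cR$.

\textup{(2)} The $2$-cocycle $c(y,y',y'')=v(y,y')v(y',y'')v(y,y'')^*$ takes values in the $q$-th roots of unity.

\textup{(3)} The class of $c$ in $H^2(\cR,\mathbf T)$ is not trivial.
\end{theo}

\subsection{A gauge group}

Let $k_1<k_2<\cdots$ be multiples of $q$, to be chosen later. Take disjoint sets $S_n$ with $|S_n|=k_n$ and put
\[ K_n=k_nk_{n+1},\qquad E_n=S_n\times S_{n+1}\times\{1,\dots,K_n\}. \]
We regard $S=\bigsqcup S_n$ and $E=\bigsqcup E_n$ as the vertices and the edges of a graph, in which $(u,u',l)$ joins $u$ to $u'$. We call $S_n$ the $n$-th level. Put
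\[ X=\Zq^E,\qquad V=\Zq^S,\qquad \Pi=\prod_n\Sym(S_n),\qquad G=V\rtimes\Pi, \]
and give $X$ its Haar measure. The group $\Pi$ permutes the edges without changing the labels $l$. Define $d:V\to X$ by $(ds)(u,u',l)=s(u)+s(u')$. The compact group $G$ acts on $X$ by
\[ (s,\sigma)x=\sigma x+ds. \]
Let $o\in V$ be equal to $(-1)^n$ on $S_n$. It is central in $G$ and acts trivially on $X$. We say that a continuous unitary representation $\rho$ of $G$ has \emph{weight one} if $\rho(o)=\zeta$. An operator valued function $F$ on $X$ is \emph{equivariant} if, for each $g\in G$, we have $F(gx)=\rho(g)F(x)\rho(g)^*$ almost everywhere.

Put $\epsilon_n=64^{-n}$. Let $\nu$ be the product measure on $X$ under which a coordinate in $E_n$ is set to $0$ with probability $1-\epsilon_n$ and is chosen uniformly otherwise. Put
\[ (\mathsf TF)(x)=\int F(x+\eta)\,d\nu(\eta). \]

\begin{lemm}\label{noline}
Suppose that each $k_n$ is large enough in terms of $q,n,k_1,\dots,k_{n-1}$. Let $\rho$ have weight one, and let $P$ be an equivariant measurable function on $X$ whose values are positive operators of trace at most $1$. Then
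\[ \bE\Tr\big((\mathsf TP)^2\big)\leq 1/2. \]
\end{lemm}

For the proof, we study the trilinear form
\[ \Lambda(F_1,F_2,F_3)=\bE\Tr(F_1F_2F_3). \]
Suppose for the moment that $\rho$ is finite dimensional and of weight one, and that the $F_j$ are $V$-equivariant and depend on finitely many coordinates. Let $e_Q$ be the spectral projections of $\rho|_V$. They are indexed by finitely supported functions $Q:S\to\Zq$ with $\langle Q,o\rangle=1$. For a character $\chi$ of $X$, put $\partial\chi(u)=\sum_{e\ni u}\chi(e)$. Then $\langle\partial\chi,o\rangle=0$. Equivariance means that the Fourier coefficients satisfy $e_Q\widehat F_j(\chi)=\widehat F_j(\chi)e_{Q-\partial\chi}$. Hence
\begin{equation}\label{expansion}
\Lambda(F_1,F_2,F_3)=\sum\Tr\big(e_{Q_1}\widehat F_1(\chi_1)\,e_{Q_2}\widehat F_2(\chi_2)\,e_{Q_3}\widehat F_3(\chi_3)\big),
\end{equation}
where the sum is over $\chi_1+\chi_2+\chi_3=0$ and $Q_j-Q_{j+1}=\partial\chi_j$, with $j$ taken modulo $3$.

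We say that $\chi$ \emph{touches} a vertex if this vertex is an end of an edge in the support of $\chi$. For a given term of \eqref{expansion}, a vertex is \emph{triple} if all three $\chi_j$ touch it. If $u$ is not triple, choose $j$ such that $\chi_j$ does not touch $u$ and put
\[ C(u)=Q_j(u)=Q_{j+1}(u). \]
This is the majority value among $Q_1(u),Q_2(u),Q_3(u)$, so it does not depend on the choice of $j$. The term is \emph{regular at level $n$} if $S_n$ contains no triple vertex and $C$ is constant on $S_n$.

\begin{lemm}\label{noregular}
No term of \eqref{expansion} is regular at every level.
\end{lemm}

\begin{proof}
Suppose that a term is regular at every level. Let $B$ be the set of vertices touched by both $\chi_1$ and $\chi_3$. Outside $B$ we have $C=Q_1$. The vertices of $B$ are not touched by $\chi_2$, so $C=Q_1-\partial\chi_1$ on $B$.

Let $\chi$ be the restriction of $\chi_1$ to the support of $\chi_3$. Its edges have both ends in $B$. Conversely, an edge of $\chi_1$ with an end in $B$ is not an edge of $\chi_2$, and so it is an edge of $\chi_3$. Thus $C=Q_1-\partial\chi$, which gives $\langle C,o\rangle=1$. But $C$ is constant on each level and $q$ divides each $k_n$, so $\langle C,o\rangle=0$.
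\end{proof}

Let $N_n$ be the Fourier multiplier which counts the edges of the support of $\chi$ with an end in $S_n$. Define $z_q$ by $e^{-z_q}=r_q(2q)^{-1/2}$.

\begin{lemm}\label{onelevel}
Suppose that the $F_j$ are also $\Sym(S_n)$-equivariant and that $\|F_j(x)\|_{\mathrm{HS}}\leq1$ for all $x$. Let $z\geq z_q$. Then the sum of the terms of
\[ \Lambda(e^{-zN_n}F_1,e^{-zN_n}F_2,e^{-zN_n}F_3) \]
which are not regular at level $n$ has modulus at most $k_n^{-1/2}$.
\end{lemm}

\begin{proof}
Regularity at level $n$ depends only on the restrictions of the $\chi_j$ to the edges with an end in $S_n$, and on the restrictions of the $Q_j$ to $S_n$. We may therefore fix all the other coordinates of $x$, prove the estimate, and integrate afterwards. The group $\Zq^{S_n}\rtimes\Sym(S_n)$ does not move the fixed coordinates. Accordingly, in this proof $\chi$ is supported on edges with an end in $S_n$, and $Q$ is a function on $S_n$.

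Let $\mathcal I$ be the disjoint union of $S_n$ and the set of non-constant functions $S_n\to\Zq$. Every $\Sym(S_n)$-orbit in $\mathcal I$ has at least $k_n$ elements. We call a vertex \emph{compatible} with a pair $(\chi,Q)$ if $\chi$ touches it. We call a function compatible with $(\chi,Q)$ if it agrees with $Q$ at all vertices not touched by $\chi$. Each pair is compatible with at most $|\chi|+q^{|\chi|}\leq(2q)^{|\chi|}$ elements of $\mathcal I$. If a term is not regular, then some $\iota\in\mathcal I$ is compatible with all three pairs $(\chi_j,Q_j)$: take a triple vertex if there is one, and take $C$ otherwise.

Define non-negative numbers by
\[ m_{j,\iota}(\chi)^2=\sum_{Q}\|e_Q\widehat F_j(\chi)\|_{\mathrm{HS}}^2,\qquad
a_{j,\iota}^2=\sum_\chi(2q)^{-|\chi|}m_{j,\iota}(\chi)^2, \]
where the first sum is over those $Q$ for which $\iota$ is compatible with $(\chi,Q)$. Parseval's identity gives $\sum_\iota a_{j,\iota}^2\leq1$. By equivariance, $a_{j,\iota}$ is constant on the orbits in $\mathcal I$, so $a_{j,\iota}\leq k_n^{-1/2}$.

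Put $f_{j,\iota}=\sum_\chi e^{-z|\chi|}m_{j,\iota}(\chi)\chi$. By (H), we have $\|f_{j,\iota}\|_{L^3}\leq a_{j,\iota}$. For fixed $\chi_1,\chi_2,\chi_3$, any one of the $Q_j$ determines the other two. By H\"older's inequality, the terms compatible with $\iota$ therefore have total absolute value at most
\[ \sum_{\chi_1+\chi_2+\chi_3=0}\ \prod_{j=1}^3e^{-z|\chi_j|}m_{j,\iota}(\chi_j)
=\bE(f_{1,\iota}f_{2,\iota}f_{3,\iota})\leq a_{1,\iota}a_{2,\iota}a_{3,\iota}. \]
The sum of the right hand side over $\iota$ is at most $k_n^{-1/2}$.
\end{proof}

Lemma \ref{onelevel} requires a strong noise, whereas $\mathsf T$ is weak. We pass from one to the other by analytic continuation, one level at a time.

\begin{proof}[Proof of Lemma \ref{noline}]
Put $t_n=\epsilon_n/2$ and $\delta_1=1/4$. Suppose that $\delta_n>0$ has been defined. By Montel's theorem and the identity theorem, there is $\delta_n'>0$ with the following property: if $h$ is holomorphic and bounded by $1$ on the sector $|\arg z|<\pi/3$ and $|h(t_n)|\geq\delta_n$, then $|h(z)|\geq\delta_n'$ for some real $z\geq z_q$. We require $k_n^{-1/2}\leq\delta_n'/2$ and put
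\[ \delta_{n+1}=\tfrac12\delta_n'(4q)^{-3k_n}. \]

Assume that $\bE\Tr((\mathsf TP)^2)>1/2$. We replace $P$ by its conditional expectation onto the coordinates in $E_1\cup\dots\cup E_m$, for a large $m$, and compress it by a large finite dimensional $G$-invariant projection. Thus we may assume that $P$ depends on finitely many coordinates and that $\rho$ is finite dimensional.

Put $\mathsf N_n=\exp(-\sum_{m\geq n}t_mN_m)$ and $F=\mathsf N_1P$. Since $e^{-t_n-t_{n+1}}\geq1-\epsilon_n$, we have $\bE\Tr F^2>1/2$. Since $F$ is positive and has trace at most $1$, we have $\Tr F^3\geq(\Tr F^2)^2$. Hence $\Lambda(F,F,F)\geq\delta_1$.

We claim that, for each $n$, there are functions $F_1,F_2,F_3$, depending only on the coordinates on which $P$ depends, with the following properties.

(i) They satisfy $\|F_j(x)\|_{\mathrm{HS}}\leq1$, and they are equivariant under $V$ and under $\Sym(S_m)$ for $m\geq n$.

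(ii) Every non-zero term of \eqref{expansion} is regular at all levels below $n$.

(iii) We have $|\Lambda(\mathsf N_nF_1,\mathsf N_nF_2,\mathsf N_nF_3)|\geq\delta_n$.

For $n=1$, take $F_j=P$. Given such functions for $n$, put $F_j'=\mathsf N_{n+1}F_j$ and
\[ h(z)=\Lambda(e^{-zN_n}F_1',e^{-zN_n}F_2',e^{-zN_n}F_3'). \]
By (A) and H\"older's inequality, $|h|\leq1$ on the sector. By (iii), $|h(t_n)|\geq\delta_n$. Choose $z\geq z_q$ with $|h(z)|\geq\delta_n'$. By Lemma \ref{onelevel}, the terms of $h(z)$ which are regular at level $n$ have a sum of modulus at least $\delta_n'/2$.

Group these terms according to the three sets $B_j\subset S_n$ of vertices touched by $\chi_j$ and the three functions $Q_j|_{S_n}$. These data determine whether a term is regular at level $n$, and there are at most $(2q)^{3k_n}$ groups. Choose one whose sum has modulus at least $\frac12\delta_n'(2q)^{-3k_n}$. Let $p_j$ be the sum of the projections $e_Q$ with $Q|_{S_n}=Q_j|_{S_n}$, and let $\bE_u$ denote integration over the edges with end $u$. The functions
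\[ 2^{-k_n}\,p_j\prod_{u\in B_j}(1-\bE_u)\prod_{u\in S_n\setminus B_j}\bE_u\ \big(e^{-zN_n}F_j\big)\qquad(j=1,2,3) \]
retain exactly the terms of the chosen group. They satisfy (i)--(iii) for $n+1$, which proves the claim.

All terms are regular at all sufficiently high levels, because the $\chi_j$ and the $Q_j$ vanish there. For large $n$, condition (ii) and Lemma \ref{noregular} therefore show that every term is zero. This contradicts (iii).
\end{proof}

\subsection{A field of automorphisms}

Let $\Gamma=\mathrm{SL}_3(\mathbf Z)$ and $\Omega=(X,\nu)^\Gamma$, and let $X_0\subset X$ be the countable subgroup of finitely supported elements. We let the following act on $X\times\Omega$.

(a) The group $X_0$ translates $x$ and fixes $\omega$.

(b) An element $g=(s,\sigma)$ of $G$ sends $(x,\omega)$ to $(gx,\sigma\omega)$, where $\sigma$ is applied at each site of $\Gamma$.

(c) The group $\Gamma$ shifts $\omega$ and fixes $x$.

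(d) A generator $\kappa$ of $\mathbf Z$ sends $(x,\omega)$ to $(x+\omega(1),\omega)$, where $1$ is the identity of $\Gamma$.

The transformations in (c) and (d) commute with those in (a) and (b). We obtain a pmp action of
\[ L=(X_0\rtimes G)\times(\Gamma*\mathbf Z). \]
It is ergodic, since $X_0\times\Gamma$ already acts ergodically. The element $o$ is central in $L$ and acts trivially.

\begin{lemm}\label{field}
Suppose that each $k_n$ is large enough in terms of $q$ and $n$. Then, on an $L$-invariant conull Borel subset of $X\times\Omega$, there are a Borel map $p\mapsto\varphi_p\in\Aut(R)$ and a Borel $1$-cocycle $(g,p)\mapsto v(g,p)\in U(R)$ of $L$ such that
\[ \varphi_{gp}=\Ad v(g,p)\circ\varphi_p,\qquad v(o,p)=\zeta. \]
If $gp=p$, then $v(g,p)$ is a $q$-th root of unity.
\end{lemm}

\begin{proof}
Put $H_n=\ell^2(S_n)$ and $R=\bigotimes_nB(H_n)$, with the normalized trace $\tau$ and its norm $\|\cdot\|_2$. Define a representation of $G$ on $H_n$ by
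\[ \pi_n(s,\sigma)\delta_u=\zeta^{-s(\sigma u)}\delta_{\sigma u}, \]
and extend it to $L$ through the quotient map $L\to G$. Put $\pi_{n,n+1}=\pi_n\otimes\pi_{n+1}$.

Let $A_n(x)$ be the square matrix with entry $K_n^{-1/2}\zeta^{x(u,u',l)}$ in row $l$ and column $(u,u')$. By a fixed enumeration of $S_n\times S_{n+1}$, we regard it as an element of $B(H_n\otimes H_{n+1})\subset R$. Then
\[ A_n(gx)=A_n(x)\pi_{n,n+1}(g)^*\qquad(g\in G). \]
Call $A_n(x)$ generic if no two of its columns are proportional. This fails with probability at most $K_n^2q^{1-K_n}$, so almost surely $A_n(x)$ is generic for all large $n$. Choose unitaries $U_n(x)\in B(H_n\otimes H_{n+1})$, depending only on $x|_{E_n}$, with $A_n=U_n|A_n|$. A generic matrix is not fixed by right multiplication by any monomial matrix other than $1$. Making the choice on orbit representatives, we may therefore assume that
\begin{equation}\label{equiv}
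U_n(gx)=U_n(x)\pi_{n,n+1}(g)^*\quad\text{for $g\in G$, whenever $A_n(x)$ is generic.}
\end{equation}

Next, we estimate the effect of the noise. Put $r=4^{-n}$. By the Marchenko--Pastur theorem (Chapter 3 of \cite{BS}), the distribution of the singular values of $A_n$ approaches the quarter circle law as $K_n\to\infty$. Its density is at most $2/\pi$. Hence $\bE\,\tau(1_{[0,r]}(|A_n|))\leq r$ if $k_n$ is large. For a matrix $A=U|A|$, put $A^{[r]}=U\min(|A|,r)$. The map $A\mapsto A^{[r]}$ is the nearest point projection onto the operator norm ball of radius $r$, so it is a contraction for $\|\cdot\|_2$. Also $\|U-r^{-1}A^{[r]}\|_2^2\leq\tau(1_{[0,r]}(|A|))$. If $\eta$ has law $\nu$, then $\bE\|A_n(x+\eta)-A_n(x)\|_2^2\leq4\epsilon_n$. It follows that
\[ \bE\|U_n(x+\eta)-U_n(x)\|_2\leq2\sqrt r+2\sqrt{\epsilon_n}/r=2^{2-n}. \]

Write $U_n(p)=U_n(x)$ for $p=(x,\omega)$. Consider the points $p$ such that, for every $p'$ in the $(\Gamma*\mathbf Z)$-orbit of $p$, the matrices $A_n(p')$ are eventually generic and $\sum_n\|U_n(\kappa p')-U_n(p')\|_2<\infty$. They form a conull Borel set, which is $L$-invariant by \eqref{equiv}. For such a point $p$ and any $g\in L$, we have
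\[ U_n(gp)=u_nU_n(p)\pi_{n,n+1}(g)^*\quad\text{with}\quad\sum_n\|u_n-1\|_2<\infty. \]
Indeed, this holds for the transformations (a)--(d), and it is preserved by products and inverses.

For even $m$, put
\[ \Phi_m(p)=\prod_{n\leq m,\ n\text{ even}}U_n(p)\ \prod_{n<m,\ n\text{ odd}}U_n(p)^*. \]
The factors in each of the two products act on disjoint pairs of tensor components. Hence $\Ad\Phi_m(p)$ converges to an automorphism $\varphi_p$, which is the composition of two infinite tensor product automorphisms. Let $u_m^{\mathrm{ev}}$ and $u_m^{\mathrm{od}}$ be the products of the $u_n$ over even and odd $n\leq m$, respectively. Both converge to unitaries. In $\Phi_m(gp)$, the unitaries $\pi_2(g),\dots,\pi_m(g)$ cancel, and we obtain
\[ \Phi_m(gp)\,\pi_{m+1}(g)\,\Phi_m(p)^*=u_m^{\mathrm{ev}}\,\pi_1(g)\,\Ad\Phi_m(p)\big((u_m^{\mathrm{od}})^*\big). \]
The right hand side converges in $\|\cdot\|_2$ to a unitary $v(g,p)$. The left hand side is a $1$-cocycle for each $m$, so $v$ is a $1$-cocycle. Since $\Ad\pi_{m+1}(g)\to\id$, we have $\varphi_{gp}=\Ad v(g,p)\circ\varphi_p$. Since $\pi_{m+1}(o)=\zeta$, we have $v(o,p)=\zeta$.

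If $gp=p$, then $v(g,p)$ is a scalar $\lambda$, and $\|\pi_{m+1}(g)-\lambda\|_2\to0$. The diagonal entries of $\pi_{m+1}(g)$ are zero or $q$-th roots of unity, so $\lambda^q=1$.
\end{proof}

From now on, the $k_n$ are fixed so that Lemmas \ref{noline} and \ref{field} both hold. The next lemma says that $v$ has no scalar counterpart.

\begin{lemm}\label{noscalar}
There is no Borel $1$-cocycle $b$ of $L$ on an invariant conull subset of $X\times\Omega$, with values in $\mathbf T$, such that $b(o,\cdot)=\zeta$.
\end{lemm}

\begin{proof}
Suppose that $b$ exists. Its restriction to $\Gamma$ is a cocycle for the Bernoulli action on $\Omega$ with values in $U(L^\infty(X))$. Since $\Gamma$ is perfect, Theorem \ref{popa} shows that this restriction is a coboundary. Replacing $b$ by a cohomologous cocycle, which does not change $b(o,\cdot)$, we may assume that $b=1$ almost everywhere on $\Gamma$. For $g\in X_0\rtimes G$, the function $b(g,\cdot)$ is then $\Gamma$-invariant, because $g$ commutes with $\Gamma$. Hence it agrees almost everywhere with
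\[ \beta(g,x)=\int b(g,(x,\omega))\,d\omega, \]
and $\beta$ is a measurable cocycle of $X_0\rtimes G$ on $X$. Put $f=b(\kappa,\cdot)$. Since $\kappa$ commutes with each $a\in X_0$, we have
\begin{equation}\label{kappa}
\beta(a,x+\omega(1))\,f(x,\omega)=f(x+a,\omega)\,\beta(a,x).
\end{equation}

Let $\rho_0$ be the right regular representation of $G$, and consider the unit vectors $J(x)=\beta(\cdot,x)\in L^2(G)$. The cocycle identity gives
\[ J(gx)=\overline{\beta(g,x)}\,\rho_0(g)J(x). \]
In particular, $J$ takes values in the subspace $\mathcal K$ on which $\rho_0(o)=\zeta$.

Fix $n$. Let $X'\subset X_0$ be the finite group of elements supported on $E_1\cup\dots\cup E_n$, with its uniform probability measure, and let $x'\in X'$ be the corresponding part of $x$. The group $G$ acts on $X'$ as a quotient of $X$. Let $\rho$ be the resulting tensor product representation on $L^2(X')\otimes\mathcal K$. It has weight one. Define a unit vector $\xi(x)$ in this space by
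\[ \xi(x)(x'+a)=\beta(a,x)J(x+a)\qquad(a\in X'), \]
and let $P(x)$ be the projection onto $\mathbf C\xi(x)$. For $a\in X'$ we have $\xi(x+a)=\overline{\beta(a,x)}\xi(x)$, so $P(x)$ does not depend on $x'$. For $g=(s,\sigma)\in G$, we have
\[ \beta(g,x+a)\beta(a,x)=\beta(\sigma a,gx)\beta(g,x), \]
which gives $\xi(gx)=\overline{\beta(g,x)}\rho(g)\xi(x)$. Thus $P$ is equivariant.

Choose random elements $\omega,\tilde\omega$ of $\Omega$, independent of $x$, whose coordinates in $E_1\cup\dots\cup E_n$ agree at every site of $\Gamma$ and whose other coordinates are independent. Put $\eta=\omega(1)$ and $\tilde\eta=\tilde\omega(1)$. Since $P$ does not depend on $x'$, we have
\[ \bE\Tr\big((\mathsf TP)^2\big)=\bE\,|\langle\xi(x+\eta),\xi(x+\tilde\eta)\rangle|^2. \]
Put $\Psi(x,\omega)=f(x,\omega)J(x+\omega(1))$. This is a field of unit vectors which does not depend on $n$. Since $\eta'=\tilde\eta'$, equation \eqref{kappa} gives
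\[ |\langle\xi(x+\eta),\xi(x+\tilde\eta)\rangle|
=\Big|\frac1{|X'|}\sum_{a\in X'}\langle\Psi(x+a,\omega),\Psi(x+a,\tilde\omega)\rangle\Big|. \]
Consequently,
\[ \bE\Tr\big((\mathsf TP)^2\big)\geq\big|\bE\langle\Psi(x,\omega),\Psi(x,\tilde\omega)\rangle\big|^2=\|\Psi_n\|_{L^2}^4, \]
where $\Psi_n$ is the conditional expectation of $\Psi$ given $x$ and the coordinates shared by $\omega$ and $\tilde\omega$. By martingale convergence, the right hand side tends to $1$ as $n\to\infty$. This contradicts Lemma \ref{noline}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cocycle}]
Let $Y$ be the quotient by the compact group $G$ of the conull set in Lemma \ref{field}, and let $\cR$ be the image of the orbit relation of $L$. It is ergodic, and it has countable classes because $G$ has countable index in $L$.

We check that $\cR$ preserves the measure. The group $\Gamma*\mathbf Z$ commutes with $G$, so it has a pmp action on $Y$. For almost every $\omega$, the sequences $(\omega(\gamma)(e))_{\gamma\in\Gamma}$, $e\in E$, are pairwise distinct. Hence $\Pi$ acts essentially freely on $\Omega$. A Borel fundamental domain $\Omega_0$ identifies $Y$ with $(X/dV)\times\Omega_0$, equipped with the product of the Haar measure and the quotient measure. In particular, $Y$ is diffuse. The relation coming from $X_0\rtimes G$ is given by the translations by $X_0$ in the first factor, so it is also pmp.

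Choose a Borel section $y\mapsto p_y$ and Borel elements $g(y,y')\in L$ with $g(y,y')p_{y'}=p_y$ and $g(y,y)=1$. Put
\[ \varphi_y=\varphi_{p_y},\qquad v(y,y')=v(g(y,y'),p_{y'}). \]
Then (1) holds. Since $c(y,y',y'')=v(g,p_y)$ for an element $g$ fixing $p_y$, (2) holds as well.

Suppose that $c$ is a coboundary. Multiplying $v(y,y')$ by scalars, we obtain a $1$-cocycle $v_0:\cR\to U(R)$. Write each point as $p=k(p)p_{y(p)}$, where $k(p)\in G$ is Borel in $p$, and put
\[ b(g,p)=v\big(k(gp)^{-1}gk(p),\,p_{y(p)}\big)\ v_0\big(y(gp),y(p)\big)^*. \]
This is the ratio of two $1$-cocycles of $L$ which implement the same automorphisms. So it is a scalar $1$-cocycle. As $o$ is central and acts trivially, $b(o,p)=\zeta$. This contradicts Lemma \ref{noscalar}.
\end{proof}

\section{Construction of Rohlin flows}\label{sec4}

We now place copies of these relations in free position. For each prime $q$, take the data of Theorem \ref{cocycle} and mark them with the index $q$. Let $I$ be the product of the set of primes with $\mathbf N$, and write $q(i)$ for the first component of $i\in I$.

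The set of solutions of a non-trivial word in $\mathrm{SO}(3)$ is closed and nowhere dense. By Mycielski's theorem (Theorem 19.1 of \cite{Ke}), some Cantor subset of $\mathrm{SO}(3)$ freely generates a free group. Let $\mathbf F_2$ be the subgroup generated by two of its points, and let $h$ be a Borel injection of $\bigsqcup_qY_q$ into the set of its other points. Fix a homomorphism $\alpha:\mathbf F_2\to\mathbf T$ with dense image. Every non-abelian free subgroup of $\mathrm{SO}(3)$ is dense. Applying this to the commutator subgroup of $\mathbf F_2$, we see that the free action $f(s,r)=(\alpha(f)s,fr)$ on $\mathbf T\times\mathrm{SO}(3)$ is ergodic.

Consider the probability space
\[ W=\prod_{i\in I}(Y_{q(i)}\times\mathbf T)\times\mathrm{SO}(3), \]
with points $w=((y_i,s_i)_i,r)$. We discard the null set on which $y_i$ and $y_j$ are $\cR_q$-equivalent for some $i\neq j$ with $q(i)=q(j)=q$. Let $\cS_i$ be the pmp relation consisting of the moves
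\begin{equation}\label{move}
(y_i,s_i,r)\longmapsto\big(y_i',\ \alpha(f)s_i,\ h(y_i')fh(y_i)^{-1}r\big),
\end{equation}
where $(y_i,y_i')\in\cR_{q(i)}$, $f\in\mathbf F_2$, and the other coordinates are unchanged. Let $\cS$ be the relation generated by the $\cS_i$.

In the coordinates $(y_i,s_i,h(y_i)^{-1}r)$, the relation \eqref{move} is the product of $\cR_{q(i)}$ and the orbit relation of $\mathbf F_2$. Therefore the $\cS_i$-invariant functions are exactly the functions of $(y_j,s_j)_{j\neq i}$, and $\cS$ is ergodic. Also, $\cS_i$ is nowhere hyperfinite. Being a product of two relations with infinite classes, it has vanishing first $\ell^2$-Betti number \cite{G}.

A non-trivial move \eqref{move} multiplies $r$ by a non-trivial reduced word which begins with $h(y_i')$ and ends with $h(y_i)^{-1}$. Within an $\cS$-class, different indices $i$ use different letters $h(\cdot)$. So there is no cancellation between the words of consecutive moves with different indices, and
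\[ \cS=*_{i\in I}\cS_i. \]

For $A\subset I$, define
\[ c_A(w,w',w'')=\prod_{i\in A}c_{q(i)}(y_i,y_i',y_i''),\qquad M_A=L(\cS,c_A). \]
Only finitely many factors in this product differ from $1$. Finally, choose rationally independent real numbers $(\lambda_j)_{j\in I}$. Let $\theta_t$ act on $W$ by multiplying each $s_j$ by $e^{\sqrt{-1}\lambda_jt}$. It preserves each $\cS_i$ and each $c_A$, so it induces a flow $\theta^A$ on $M_A$.

\begin{theo}\label{absorb}
For each $A\subset I$, the algebra $M_A$ is a non-McDuff $\mathrm{II}_1$ factor and the flow $\theta^A$ has the Rohlin property. Moreover, there is an isomorphism $M_A\otimes R\to M_\emptyset\otimes R$ which conjugates $\theta^A\otimes\id_R$ to $\theta^\emptyset\otimes\id_R$.
\end{theo}

\begin{proof}
Since $\cS$ is ergodic, $M_A$ is a $\mathrm{II}_1$ factor. It is the free product of the algebras $L(\cS_i,c_A)$ amalgamated over $D=L^\infty(W)$.

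First, we show that its central sequences lie in $D$, by the usual argument for free products (compare Theorem 8 of Ueda \cite{U}). Let $p_i$ be the projection of $L^2(M_A)\ominus L^2(D)$ onto the closed span of the reduced words which begin in $L(\cS_i,c_A)$. The $p_i$ are orthogonal and have sum $1$. Let $u_i\in L(\cS_i,c_A)$ be the unitary given by \eqref{move} with $y_i'=y_i$ and with $f$ a generator of $\mathbf F_2$. It normalizes $D$, and $\Ad u_i$ sends the range of $1-p_i$ into the range of $p_i$. Let $(x_n)$ be a central sequence and put $\xi_n=x_n-E_D(x_n)$. Then
\[ \|(1-p_i)\xi_n\|_2\leq\|p_i\xi_n\|_2+o(1), \]
so $\|p_i\xi_n\|_2^2\geq\frac12\|\xi_n\|_2^2-o(1)$. Using three values of $i$, we get $\|\xi_n\|_2\to0$. Hence the central sequence algebra is abelian and $M_A$ is not McDuff.

Next, fix $p\in\mathbf R$. Choose distinct indices $i_n,j_n$ which leave every finite subset of $I$. Choose integers $a_n,b_n$ with $a_n\lambda_{i_n}+b_n\lambda_{j_n}\to p$. The unitary $s_{i_n}^{a_n}s_{j_n}^{b_n}\in D$ commutes with $L(\cS_i,c_A)$ for $i\neq i_n,j_n$. It is an eigenvector of $\theta^A_t$ with eigenvalue $\exp(-\sqrt{-1}(a_n\lambda_{i_n}+b_n\lambda_{j_n})t)$. This proves the Rohlin property.

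For the last assertion, suppose that $A\neq\emptyset$ and identify $R$ with $\bigotimes_{i\in A}R$. Put
\[ \varphi_w=\bigotimes_{i\in A}(\varphi_{q(i)})_{y_i},\qquad v(w,w')=\bigotimes_{i\in A}v_{q(i)}(y_i,y_i'). \]
Then $\varphi_w=\Ad v(w,w')\circ\varphi_{w'}$ and $v(w,w')v(w',w'')=c_A(w,w',w'')v(w,w'')$. Both $M_A\otimes R$ and $M_\emptyset\otimes R$ are generated by the bounded $R$-valued kernels on $\cS$ which are supported on finitely many graphs. Define a bijection of this space of kernels by
\[ (\Theta a)(w,w')=\varphi_w\big(a(w,w')\big)\,v(w,w'). \]
For $a,b\in R$, we have
\[ \varphi_w(a)v(w,w')\,\varphi_{w'}(b)v(w',w'')=\varphi_w\big(c_A(w,w',w'')ab\big)v(w,w''). \]
Hence $\Theta$ carries the twisted product to the untwisted one. It is unital and is an isometry of $L^2(\cS;L^2(R))$. Thus it extends to a unitary which implements an isomorphism $M_A\otimes R\cong M_\emptyset\otimes R$. Since $\varphi$ and $v$ do not depend on the coordinates $s_i$, this isomorphism intertwines the flows.
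\end{proof}

\section{Classification of Rohlin flows}\label{sec5}

By Theorem \ref{absorb}, the set $A$ is forgotten after tensoring with $R$. In this section, we recover it from the flow $\theta^A$, and we recover a part of it from the factor $M_A$ alone.

\begin{theo}\label{classification}
Let $A,B\subset I$.

\textup{(1)} If $M_A$ and $M_B$ are stably isomorphic, then $q(A)=q(B)$.

\textup{(2)} The flows $\theta^A\otimes\id_{B(\ell^2)}$ and $\theta^B\otimes\id_{B(\ell^2)}$ are cocycle conjugate if and only if $A=B$.
\end{theo}

Suppose that an isomorphism $M_A\otimes B(\ell^2)\to M_B\otimes B(\ell^2)$ is given. Each $L(\cS_i,c_B)$ contains a unital copy of $L(\mathbf F_2)$. So Theorem \ref{cartan} applies to $M_B$, written as the amalgamated free product of one of these algebras and the algebra generated by the others. Uniqueness of the Cartan subalgebra passes to amplifications. After an inner perturbation, the isomorphism therefore preserves $D\otimes\ell^\infty$. It induces an automorphism of the amplification of $\cS$ on $W\times\mathbf N$.

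Let $\Delta(w)$ be the $W$-component of the image of $(w,1)$. Up to a null set, $W$ has a countable partition into sets on which $\Delta$ is injective and scales the measure. Moreover,
\begin{equation}\label{delta}
(w,w')\in\cS\iff(\Delta w,\Delta w')\in\cS,\qquad[\Delta^*c_B]=[c_A]\ \text{ in }H^2(\cS,\mathbf T).
\end{equation}

\begin{lemm}\label{vertex}
Fix $i\in I$. There is an $\cS_i$-invariant measurable assignment $w\mapsto(j(w),C(w))$, where $j(w)\in I$ and $C(w)$ is an $\cS_{j(w)}$-class contained in the $\cS$-class of $\Delta(w)$. It is unique up to a null set.
\end{lemm}

\begin{proof}
Restrict $\cS_i$ to a set of the above partition, and apply Theorem \ref{kurosh} to its image under $\Delta$. This gives an invariant assignment on each set of a finer countable partition of $W$. Extend each of these assignments to the $\cS_i$-saturation of its domain, and at each point use the first one which is defined.

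For uniqueness, consider an $\cS$-class. Form the bipartite graph whose vertices are its points and the $\cS_j$-classes contained in it, $j\in I$, with edges given by membership. By freeness, this graph is a tree. Suppose that two assignments differ on a non-null set, which is then $\cS_i$-invariant. The first point on the geodesic between their values defines an $\cS_i$-invariant measurable map from this set to $W$. It is countable-to-one by \eqref{delta}. So $\cS_i$ has a measurable transversal on this set. This is impossible for a pmp relation with infinite classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
(1) Let $i\in A$, and apply Lemma \ref{vertex}. Choose $j$ such that the $\cS_i$-invariant set $W_j=\{w: j(w)=j\}$ is not null. We claim that
\begin{equation}\label{match}
j\in B\quad\text{and}\quad q(j)=q(i).
\end{equation}
Choose $\Delta'(w)\in C(w)$ measurably. Then $\Delta'$ is a homomorphism from $\cS_i|_{W_j}$ to $\cS_j$. Since $(\Delta'w,\Delta w)\in\cS$, the cocycles $(\Delta')^*c_B$ and $\Delta^*c_B$ are cohomologous. If \eqref{match} fails, the values of $c_B$ on $\cS_j$ lie in a finite group of order prime to $q(i)$. The values of $c_A$ on $\cS_i$ are $q(i)$-th roots of unity. By \eqref{delta}, the restriction of $c_A$ to $\cS_i|_{W_j}$ is then a coboundary.

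The set $W_j$ depends only on $(y_l,s_l)_{l\neq i}$. Restrict to the moves \eqref{move} with $f=1$, and use Fubini's theorem to fix $(y_l)_{l\neq i}$, $(s_l)_{l\in I}$ and $h(y_i)^{-1}r$. We find that $c_{q(i)}$ is a coboundary on $\cR_{q(i)}$, contrary to Theorem \ref{cocycle}. This proves \eqref{match}. Hence $q(A)\subset q(B)$, and equality follows by symmetry.

(2) Suppose that the given isomorphism is a cocycle conjugacy. It remains one after the inner perturbation. Both flows preserve $D\otimes\ell^\infty$, so the unitaries of the cocycle normalize this algebra. Therefore, for each $t$,
\[ (\Delta\theta_tw,\theta_t\Delta w)\in\cS\quad\text{for almost every }w. \]
Fix $i\in A$. By the uniqueness in Lemma \ref{vertex}, we have $j(\theta_tw)=j(w)$ and $C(\theta_tw)=\theta_tC(w)$ almost everywhere.

If $j(w)\neq i$, then the coordinate $s_i$ is constant on $C(w)$. Let $\psi(w)$ be its value, and put $\psi(w)=0$ if $j(w)=i$. Then $\psi\circ\theta_t=e^{\sqrt{-1}\lambda_it}\psi$. Since $\psi$ is $\cS_i$-invariant, it is a function of $(y_l,s_l)_{l\neq i}$. The eigenfrequencies of the flow on these coordinates are integer combinations of the $\lambda_l$ with $l\neq i$. Rational independence forces $\psi=0$, so $j(w)=i$ almost everywhere. By \eqref{match}, we have $i\in B$. Thus $A\subset B$, and $A=B$ by symmetry.
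\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (1), take the factors $M_A$ with $A=\mathcal P\times\{1\}$, where $\mathcal P$ runs over all sets of primes, and apply Theorems \ref{absorb} and \ref{classification} (1).

For (2), let $A$ run over the subsets of $\{2\}\times\mathbf N$ which are infinite and have infinite complement in $\{2\}\times\mathbf N$. Any two such sets $A,B$ are related by a permutation of $I$ which preserves the map $q$. The corresponding permutation of the coordinates of $W$ preserves $\cS$ and carries $c_A$ to $c_B$. So all these $M_A$ are isomorphic to one factor $M$. Transport the flows $\theta^A$ to $M$, and apply Theorems \ref{absorb} and \ref{classification} (2).
\end{proof}

\begin{rema}
For strong cocycle conjugacy, cancellation of $R$ does hold. By Theorem 5.14 of Masuda--Tomatsu \cite{MT}, two Rohlin flows $\theta^1,\theta^2$ on a $\mathrm{II}_1$ factor are strongly cocycle conjugate exactly when every $\theta^1_t\circ\theta^2_{-t}$ is approximately inner. By Connes \cite{C2}, an automorphism $\sigma$ of a $\mathrm{II}_1$ factor is approximately inner exactly when $\sigma\otimes\id_R$ is. Theorem \ref{main} (2) thus gives a structural difference between the two equivalence relations compared in \cite{S}. The strong one can be tested after tensoring with $R$, and usual cocycle conjugacy cannot, even up to amplification.
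\end{rema}

\end{document}
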